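\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\bG}{\mathbb G}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fK}{\mathfrak K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
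\newcommand{\PPi}{\boldsymbol\Pi}
\newcommand{\1}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title[Singular heat equations with general Gaussian noise]{Singular heat equations with general Gaussian noise: a sharp criterion, and a discretization of the fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the generalized KPZ system
\[
\partial_t u=\Delta u+f(u,\nabla u)+\sum_i\sigma_i(u)\,\xi_i
\]
in any dimension, driven by two or more independent copies of an \emph{arbitrary} stationary Gaussian noise. We prove that its renormalized model converges if and only if the spectral measure of the noise satisfies one explicit integral condition, of Dalang type. The same method gives a BPHZ theorem for general subcritical equations, with no regularity assumption on the spectral measure.

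For a space-time fractional noise, we obtain the exact range of Hurst indexes in which the generalized KPZ, quadratic and $\Phi^4$ models converge. In the whole of this range, the noise may be replaced by an interpolation of the rectangular increments of the fractional sheet, with constant counterterms and a polynomial rate in the mesh size.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Our aim is to determine for which Gaussian noises a singular heat equation can be renormalized, and to approximate the result from discrete data. Three equations, in space dimension $d\ge1$, will guide us:
\begin{align}
\partial_t u&=\Delta u+f(u,\nabla u)+\textstyle\sum_i\sigma_i(u)\,\xi_i ,\tag{E1}\label{E1}\\
\partial_t u&=\Delta u+u^2+\xi ,\tag{E2}\label{E2}\\
\partial_t u&=\Delta u-u^3+\xi .\tag{E3}\label{E3}
\end{align}
In \eqref{E1}, $u$ is vector-valued, the coefficients are smooth, and $f$ is a polynomial of degree at most two in $\nabla u$. Each noise is a centered stationary Gaussian distribution on $\R^{1+d}$, and so its law is described by a spectral measure $\mu$. The example we have most in mind is the derivative $\dot B=\partial_t\partial_{x_1}\cdots\partial_{x_d}B$ of a fractional sheet of Hurst indexes $H=(H_0,\dots,H_d)\in(0,1)^{1+d}$, for which
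\begin{equation}\label{frac}
\mu(d\zeta)=c_H\prod_{a=0}^d|\zeta_a|^{1-2H_a}\,d\zeta .
\end{equation}

Deya and Marty \cite{DM} discretized the linear equation $\partial_t\Psi=\Delta\Psi+\dot B$ for $d=1$ and $2H_0+H_1<1$, as a preparation for singular nonlinear equations. Their scheme uses the increments of a sheet that has first been smoothed at a scale much coarser than the grid, and they ask whether this smoothing can be dropped. For nonlinear equations, a more basic question comes first: for which noises is there a limit to approximate?

In classical settings this question has a clean answer. The It\^o theory of the heat equation is governed by Dalang's integral condition \cite{Da}. For differential equations, Coutin and Qian \cite{CQ} found the threshold $H>\frac14$ for the interpolations of a fractional Brownian motion, and Friz and Victoir \cite{FV} reduced the construction of a Gaussian rough path to one condition on the covariance.

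For singular SPDEs, the theory of regularity structures \cite{Ha,BHZ,BCCH} reduces the problem to the convergence of a random \emph{model}, and two kinds of results are available. The general BPHZ theorems assume either that the covariance is regular away from the origin \cite{CH}, or a spectral gap inequality in a Sobolev norm \cite{LOTT,HS,BH} (see also \cite{GT} for a class of long-range noises). For a stationary Gaussian field, such an inequality amounts to a spectral density bounded by a power of the frequency. This holds for \eqref{frac} only if all the $H_a$ are at most $\frac12$. Beyond this case, fractional models have been built tree by tree. For the multiplicative heat equation, Deya \cite{De1,De2} reached $2H_0+H_1>\frac32$ when $d=1$, and Chen, Deya, Ouyang and Tindel \cite{CDOT} treated the second-order regime in any dimension. Schaeffer \cite{Sc} studied the first regimes of \eqref{E2}. It is also known that variances can blow up before the equation becomes critical \cite{Ho,OO,Sc,GH}.

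A general answer has to deal with three difficulties.

\smallskip\noindent
$(i)$ The measure $\mu$ may be singular, or concentrated near hyperplanes as in \eqref{frac}. This concentration moves the threshold, which is therefore not a function of the H\"older regularity of the noise.

\smallskip\noindent
$(ii)$ The number of divergent trees is unbounded near criticality. A condition that involves two noises must thus propagate to trees of any size.

\smallskip\noindent
$(iii)$ An interpolated noise is only stationary under a lattice. Expectations oscillate, and high frequencies are aliased to low ones.

\smallskip
Our strategy has three steps.

\smallskip\noindent
\textbf{(1) Renormalization scale by scale.} We remove from the kernels and from the noise all the scales larger than $2^{-j}$, and study how the renormalized trees vary with $j$. This idea, together with the treatment of expectations, is borrowed from the renormalization group approach of Kupiainen \cite{Ku} and Duch \cite{Du} (see also \cite{CF}). In place of cumulant bounds, we use a family of \emph{algebra norms} on random variables, for which averaging in space-time produces a gain.

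\smallskip\noindent
\textbf{(2) Construction of the model.} An exact formula expresses the recentered model at scale $2^{-j}$ through the truncated trees. The model bounds then follow pathwise.

\smallskip\noindent
\textbf{(3) Choice of the norms.} We build the norms from the spectral distribution of the chaos kernels, first for an arbitrary $\mu$, and then in a finer way for the fractional noise and its discretization. These norms are the main new ingredient.

\subsection{Approximation schemes and renormalized models}\label{sec:setting}

Let $D=1+d$, $\fs=(2,1,\dots,1)$ and $|\fs|=d+2$. For a point or a frequency $z\in\R^D$, we set $|z|=\max_a|z_a|^{1/\fs_a}$ and $\jb z=1+|z|$, and $\lambda z$ stands for the parabolic dilation $(\lambda^{\fs_a}z_a)_a$. For a multi-index, $|\ell|_\fs=\sum_a\fs_a\ell_a$. For a test function, $\varphi_j=2^{j|\fs|}\varphi(2^j\cdot)$. Finally, $e_\zeta(z)=e^{2\pi\imath\zeta\cdot z}$.

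The noises $(\xi_\fl)$ form a finite family of real, centered, jointly Gaussian and jointly stationary tempered distributions. Each of them can be written $\xi=\int e_\zeta\,W(d\zeta)$, with $\E|\int h\,dW|^2=\int|h|^2d\mu$. We say that $\xi$ is \emph{of type $H$} if
\begin{equation}\label{typeH}
\mu\big(q+[0,1)^D\big)\asymp w(q):=\prod_a(1+|q_a|)^{1-2H_a},\qquad q\in\Z^D .
\end{equation}
This covers $\dot B$, and also its spatially periodic analogues. We use two approximations, for $n\ge1$.

\smallskip\noindent
\emph{Filters.} A filter is a Borel function $m$ such that $m(-\zeta)=\overline{m(\zeta)}$, $|m(\zeta)-1|\lesssim|\zeta|$, and $|m(\zeta)|\lesssim_M\jb\zeta^{-M}$ for all $M$. We then set $\xi^n=\int m(2^{-n}\zeta)\,e_\zeta\,W(d\zeta)$. Mollifiers and the sharp cut-offs of \cite{DM} are examples.

\smallskip\noindent
\emph{Grid increments.} Let $\bL_n=2^{-n}\Z^D$ and $\square_n=2^{-n}[0,1)^D$, and fix a real $\varrho\in\mathcal C_c^\infty$ with $\sum_{x\in\Z^D}\varrho(\cdot-x)=1$. For a noise of type $H$, we set
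\begin{equation}\label{grid}
\xi^n(z)=\sum_{x\in\bL_n}\xi(\1_{x+\square_n})\,\varrho_n(z-x).
\end{equation}
The coefficients are well defined, because the Fourier transform of $\1_{\square_n}$ lies in $L^2(\mu)$. When $\xi=\dot B$, they are the rectangular increments of $B$ itself.

\smallskip
Next, fix a complete, normal, subcritical rule, and the associated reduced regularity structure of \cite{BHZ}. Noise types $\fl$ have degrees $|\fl|<0$. Kernel types $\ft$ have degrees $|\ft|>0$, and come with kernels $K_\ft=\sum_{i\ge0}K_{\ft,i}$, where $K_{\ft,i}$ is supported in $\{|z|\le2^{-i}\}$ and
\begin{equation}\label{ker}
|\partial^\ell K_{\ft,i}|\lesssim_\ell2^{i(|\fs|-|\ft|+|\ell|_\fs)} .
\end{equation}
A tree $T$ has a root $\rho$. Each edge $e$ leaves a node $e_-$ and carries a type and a derivative $\fe(e)$. Its degree $|e|$ is the degree of its type minus $|\fe(e)|_\fs$. A kernel edge ends at a node $e_+$, while the tip of a noise edge is not counted as a node. We write $T^\fn$ for $T$ with polynomial decorations $\fn$ on its nodes, so that $|T^\fn|=\sum_e|e|+|\fn|_\fs$, and $r(T)$ for the number of noise edges. We call $T$ \emph{branched} if at least two edges leave its root. The set of trees is stable under taking subtrees, and only finitely many of them lie below a given degree. As usual, \emph{we assume that no tree containing a noise has an integer degree}; this can be arranged by lowering the noise degrees slightly.

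Let $\cT_-$ be the set of branched $T^\fn$ with $\fn(\rho)=0$ and $|T^\fn|<0$. By \cite[Section 6]{BHZ}, smooth noises $\eta$ and counterterms $g:\cT_-\to\R$ define an admissible model $Z(\eta,g)=(\Pi,\Gamma)$, with an uncentered version $\PPi$. The formulas are recalled in \eqref{BHZ} and \eqref{recenter}. Let $\tau_z$ be obtained from $\tau$ by replacing the monomials $X^\ell$ with $(X-z)^\ell$. For $\eta=\xi^n$, the function $z\mapsto\E(\PPi\tau_z)(z)$ is constant for a filter, and periodic for \eqref{grid}. We let $g_n$ be the unique choice of constants for which it has mean zero for all $\tau\in\cT_-$, and we set
\[
Z^n:=Z(\xi^n,g_n).
\]
For a filter, this is the BPHZ model. Let $\|Z;Z'\|_{\gamma,\fK}$ be the distance of \cite{Ha} between models, in degrees less than $\gamma$ and on a compact set $\fK$. We say that $Z^n$ \emph{converges} to $Z$ if $\E\|Z^n;Z\|_{\gamma,\fK}^p\to0$ for all $p,\gamma,\fK$. The convergence is \emph{geometric} if this quantity is $O(2^{-\nu np})$ for some $\nu=\nu(\gamma)>0$; it then also holds almost surely.

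\smallskip
For \eqref{E1}, \eqref{E2} and \eqref{E3}, we set $b=2,4,3$, respectively. The kernel $K$ is the truncated heat kernel of \cite[Lemma 5.5]{Ha}, and the noises have an irrational degree $-\beta$, with $0<\beta<b$. Give weight $b-2+|\fe(e)|_\fs$ to a kernel edge and weight $b$ to a noise edge, and let the weight of a node be that of the edges leaving it. The rule allows every node of weight less than $b$, together with the following nodes of weight $b$:
\[
\Xi_i\,\cI^k\ \text{and}\ \partial_a\cI\,\partial_{a'}\cI\,\cI^k\ (k\ge0)\ \text{for \eqref{E1}},\qquad \Xi\ \text{and}\ \cI^2\ \text{for \eqref{E2}},\qquad \Xi\ \text{and}\ \cI^3\ \text{for \eqref{E3}}.
\]
Counting edges gives
\begin{equation}\label{count}
|T|=r(T)(b-\beta)-b+\df(T),\qquad \df(T):=\sum_v\big(b-\text{weight}(v)\big)\in\mathbb N .
\end{equation}
This rule is subcritical. It is also complete since, by \eqref{count}, contracting a subtree of negative degree creates a node of weight less than $b$.

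\subsection{Main convergence statements}

Our first result characterizes the Gaussian noises that can drive \eqref{E1}.

\begin{theorem}\label{thm:iff}
Consider \eqref{E1} with at least two independent noises, all with spectral measure $\mu$. The following assertions are equivalent.

\noindent$(i)$ For some $\varepsilon\in(0,1)$,
\begin{equation}\label{dalang}
\iint\frac{\mu(d\zeta)\,\mu(d\zeta')}{\jb\zeta^{4}\,\jb{\zeta+\zeta'}^{4-\varepsilon}}<\infty .
\end{equation}

\noindent$(ii)$ For some $\beta\in(1,2)$, the models $Z^n$ converge for every filter, to a limit that does not depend on the filter.

\noindent$(iii)$ For some $\beta\in(1,2)$, some filter and some deterministic counterterms $g'_n$, the norms of the models $Z(\xi^n,g_n')$ are bounded in probability.

Moreover, $(ii)$ holds for all irrational $\beta\in(2-\frac\varepsilon4,2)$ and for any number of noises, independent or not, whose spectral measures satisfy \eqref{dalang}.
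\end{theorem}

For a general rule, the relevant quantity is the energy
\begin{equation}\label{energy}
\cE_{\beta,\theta}(\mu):=\iint\frac{\mu(d\zeta)\,\mu(d\zeta')}{(\jb\zeta\jb{\zeta'})^{2\beta-\theta}\,\jb{\zeta-\zeta'}^{2\theta}} .
\end{equation}

\begin{theorem}\label{thm:gen}
Consider any rule as in Section \ref{sec:setting}. Let $\theta>0$ be such that $|T|>-\theta$ for every branched tree with $r(T)\ge2$. Assume that for each $\fl$ there is $\beta_\fl<-|\fl|$ with $\cE_{\beta_\fl,\theta}(\mu_\fl)<\infty$. Then $Z^n$ converges geometrically for every filter, to a limit that does not depend on the filter.
\end{theorem}

In the fractional case, we set $\theta_1(H)=\beta_H:=\sum_a\fs_a(1-H_a)$ and, for $k\ge2$,
\[
\Lambda_k(H):=\sum_a\fs_a\Big(1-\frac1{2k}-H_a\Big)_+,\qquad
\theta_k(H):=\sum_a\fs_a\min\Big(\frac12,\,k(1-H_a)\Big)=k\big(\beta_H-\Lambda_k(H)\big).
\]

\begin{theorem}\label{thm:frac}
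Let all the noises be of type $H$, with degree $-\beta<-\beta_H$.

\noindent$(i)$ Consider any rule such that $|T|>-\theta_k(H)$ whenever $T$ is branched, $1\le k\le r(T)$ and $r(T)-k$ is even. Then $Z^n$ converges geometrically, for every filter and for every grid approximation \eqref{grid}, and all the limits coincide.

\noindent$(ii)$ For $\beta$ close enough to $\beta_H$, this applies under the following conditions:
\begin{equation}\label{table}
\begin{array}{lll}
\text{for \eqref{E1}:}\quad&\beta_H<2\quad\text{and}\ &\Lambda_2(H)<1,\\
\text{for \eqref{E2}:}&\beta_H<4\quad\text{and}&\Lambda_2(H)<2,\\
\text{for \eqref{E3}:}&\beta_H<3\quad\text{and}&\Lambda_3(H)<2.
\end{array}
\end{equation}

\noindent$(iii)$ These conditions are sharp. The first inequality expresses subcriticality. Suppose that it holds and that the second one fails. Let $\tau_*$ be, respectively, $\Xi_2\cI(\Xi_1)$ with $\xi_1,\xi_2$ independent, $\cI(\Xi)^2$, or $\cI(\Xi)^3$. Then there is a test function $\varphi$ such that, for both approximations and any deterministic counterterms, no subsequence of $(\PPi^n\tau_*)(\varphi)$ is bounded in probability.
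\end{theorem}

\begin{corollary}\label{cor}
Consider \eqref{E1} on the torus $\mathbb T^d$, with a H\"older continuous initial datum. Assume either that the noises satisfy \eqref{dalang} and $\xi^n$ is given by a filter, or that they are of type $H$ as in \eqref{table} and $\xi^n$ is either of our approximations. Let $u^n$ be the classical solution of
\begin{equation}\label{ren-eq}
\partial_tu^n=\Delta u^n+f(u^n,\nabla u^n)+\sum_i\sigma_i(u^n)\,\xi_i^n+\sum_{\tau\in\cT_-}g_n(\tau)\,\Upsilon_\tau(u^n,\nabla u^n),
\end{equation}
where the $\Upsilon_\tau$ are the functions built from $f$ and $\sigma$ in \cite{BCCH}, symmetry factors included. There are a random time $T_*>0$ and a continuous field $u$, neither of which depends on the approximation, such that for every random time $T<T_*$, $u^n\to u$ uniformly on $[0,T]\times\mathbb T^d$, in probability. In the fractional case the convergence is almost sure.
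\end{corollary}

\begin{remark}
Let $G$ be the Green function of $\partial_t-\Delta+1$. Condition \eqref{dalang} says that the spectral measure of the second Picard iterate $G*(\xi_2\,G*\xi_1)$ is finite and has a moment of positive order. Thus the whole model exists as soon as this single field is H\"older continuous. For a fractional noise that depends only on time, \eqref{dalang} reads $H>\frac14$, as in \cite{CQ}. For a noise that is white in time, with spatial spectral measure $\mu_0$, it reads $\iint\jb k^{-2}\jb{k+k'}^{\varepsilon-2}\mu_0(dk)\mu_0(dk')<\infty$. This should be compared with Dalang's condition $\int\jb k^{-2}\mu_0(dk)<\infty$.
\end{remark}

\begin{remark}
If $\mu(d\zeta)\lesssim\jb\zeta^{2\beta_0-|\fs|}d\zeta$, then $\cE_{\beta,|\fs|/2}(\mu)<\infty$ for all $\beta>\beta_0$. Theorem \ref{thm:gen} then gives the condition $|T|>-|\fs|/2$ known from the spectral gap approach \cite{HS}. In particular, for mollifiers and $\max_aH_a\le\frac12$, the convergence in Theorem \ref{thm:frac} is essentially contained in \cite{HS}.
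\end{remark}

\begin{remark}
For $d=1$, the conditions \eqref{table} become
\[
H_0>\tfrac14\ \text{and}\ 2H_0+H_1>\tfrac54\ \text{ for \eqref{E1}},\quad 2H_0+H_1>\tfrac14\ \text{ for \eqref{E2}},\quad 2H_0+H_1>\tfrac12\ \text{ for \eqref{E3}}.
\]
The line $2H_0+H_1=\frac54$ already appears in the Skorohod theory of the linear multiplicative equation \cite{ChHu,LHW}. The numbers $1-\frac1{2k}$ in $\Lambda_k$ are the thresholds of the Breuer--Major theorem \cite{BM}.
\end{remark}

Sections \ref{sec:multi} and \ref{sec:model} carry out steps (1) and (2). Theorems \ref{thm:iff} and \ref{thm:gen} are proved in Section \ref{sec:general}, and Theorem \ref{thm:frac} in Section \ref{sec:frac}. Section \ref{sec:last} returns to the equations.

\section{Renormalization scale by scale}\label{sec:multi}

From now on, the $\sigma$-field is the one generated by $\xi$, and $U_x$ denotes the shift of random variables by $x\in\R^D$. Fix $n\ge1$, and let $\bL$ be either $\R^D$ or $\bL_n$. A random field $Y$ is \emph{covariant} if $Y(z+x)=U_xY(z)$ for all $x\in\bL$. In this case $\overline\E Y$ denotes the mean of the periodic function $\E Y(\cdot)$. Proportional constants never depend on $n$, on the scales $i,j$, or on base points.

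Let $\eta=(\eta_\fl)$ be smooth real covariant fields in the first chaos. For a tree $T$, attach a variable $y_v\in\R^D$ to each node, and set
\[
J_e(y)=\partial^{\fe(e)}K_\ft(y_{e_-}-y_{e_+})\qquad\text{or}\qquad J_e(y)=\partial^{\fe(e)}\eta_\fl(y_{e_-}),
\]
according to the type of $e$. Extend $g$ by zero outside $\cT_-$. For a tree $S$ with at least one edge, define a distribution in the variables of $S$ by
\[
L_S(\psi)=\sum_\fm\frac{g(S^\fm)}{\fm!}\int\partial^\fm\psi(z,\dots,z)\,dz ,
\]
and let $L_S=1$ if $S$ is a single node without edges. We then set
\begin{equation}\label{F}
F_T=\sum_{A}\ \prod_{e\in A}J_e\ \bigotimes_{S\in T\setminus A}L_S .
\end{equation}
Here $A$ runs over the sets of edges of $T$, and $T\setminus A$ is the set of connected components that remain once $A$ has been removed.

Take $y_\rho$ and the \emph{edge variables} $y_{e_-}-y_{e_+}$ as coordinates. Each term of \eqref{F} is then a smooth function times a tensor product of compactly supported distributions in the edge variables. It is therefore well defined. For any smooth $h$, integrating $F_Th$ over the edge variables gives a smooth function $F_T[h]$ of $y_\rho$.

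\begin{lemma}\label{lem:Pi}
For the model $Z(\eta,g)$, one has $\PPi T^\fn=F_T\big[\prod_vy_v^{\fn(v)}\big]$.
\end{lemma}

\begin{proof}
The definition in \cite{BHZ} is
\begin{equation}\label{BHZ}
\PPi T_\fe^\fn=\sum_{B}\sum_{\fn',\fe'}\frac1{\fe'!}\binom{\fn}{\fn'}\,g\big(B^{\fn'+\pi\fe'}\big)\ \PPi^{\rm can}(T/B)_{\fe+\fe'}^{\fn-\fn'} .
\end{equation}
In this formula, $B$ is a subforest, $g$ is multiplicative over its components, and $T/B$ is the contracted tree. The decoration $\fn'$ lives on the nodes of $B$, $\fe'$ lives on the edges leaving $B$, and $\pi\fe'(v)=\sum_{e_-=v}\fe'(e)$. Finally, $\PPi^{\rm can}$ is the canonical lift.

Now let $B$ be formed by the edges outside $A$ in \eqref{F}. At a node $v$ of $B$, the operator $\partial^{\fm(v)}/\fm(v)!$ acts on $y_v^{\fn(v)}$ and on the factors $J_e$ with $e\in A$ and $e_-=v$. It does not act on an incoming edge of $A$, because $\fm$ vanishes at the roots of $B$. Leibniz's rule then gives \eqref{BHZ}.
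\end{proof}

Write $(y-y_\rho)^\fm=\prod_v(y_v-y_\rho)^{\fm(v)}$. By Lemma \ref{lem:Pi}, our centering condition reads
\begin{equation}\label{center}
\overline\E\,F_T\big[(y-y_\rho)^\fm\big]=0\qquad\text{for all }T^\fm\in\cT_- .
\end{equation}
The term $A=\emptyset$ contributes exactly $g(T^\fm)$, and the other terms only involve smaller trees. So \eqref{center} does determine $g$, and \emph{we make this choice from now on}. By induction, $g(T^\fm)=0$ when $r(T)$ is odd. Hence $F_T$ only has components in the chaoses of order $k\le r(T)$ with $r(T)-k$ even.

Let us now truncate. Fix a real even $\chi$ such that $\widehat\chi$ is smooth, equal to $1$ on $\{|\zeta|\le1\}$ and supported in $\{|\zeta|\le2\}$. Set $K_\ft^j=\sum_{i\ge j}K_{\ft,i}$ and
\[
\eta^0=\eta,\qquad \eta^j=\eta-\chi_j*\eta\quad(1\le j\le n),\qquad \eta^j=0\quad(j>n),\qquad \eta_{(j)}=\eta^j-\eta^{j+1}.
\]
Define $J_e^j$ and $F_T^j$ from $K^j$ and $\eta^j$, \emph{with the same counterterms $g$}. Expanding $J_e^j=(J_e^j-J_e^i)+J_e^i$ in \eqref{F}, we get for all $i,j$
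\begin{equation}\label{flow}
F_T^j=\sum_A\ \prod_{e\in A}(J_e^j-J_e^i)\bigotimes_{S\in T\setminus A}F_S^i .
\end{equation}

Below, $\mathbf P_k$ is the projection on the $k$-th chaos. Random variables are complex-valued and have a finite chaos expansion, and constants may depend on its order.

\begin{definition}
An \emph{averaging scale} with exponents $(\theta_k)_{k\ge1}$ is a family of $[0,\infty]$-valued norms $\|Y\|_j=|\E Y|+\sum_{k\ge1}\|\mathbf P_kY\|_j$, $0\le j\le n$, which are lower semicontinuous for $L^2$ convergence and satisfy the following for $j\le i\le n$.

\noindent$(a)$ $\|Y\|_{L^2(\Omega)}\lesssim\|Y\|_j\le\|Y\|_i$.

\noindent$(b)$ $\|YY'\|_j\lesssim\|Y\|_j\|Y'\|_j$.

\noindent$(c)$ If $Y$ is an $L^2$-continuous covariant field in the $k$-th chaos, $k\ge1$, then
\[
\|\varphi_j*Y(z)\|_j\lesssim2^{-\theta_k(i-j)}\sup_{z'}\|Y(z')\|_i ,
\]
with a constant controlled by a Schwartz seminorm of $\varphi$.

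For $j>n$, we set $\|\cdot\|_j=\|\cdot\|_n$.
\end{definition}

Lower semicontinuity gives Minkowski's inequality for series and integrals. For a Schwartz function $\psi$ of several variables $y_v$, set
\[
\psi_z^j(y)=2^{j|\fs|}\psi\big((2^j(y_v-z))_v\big),
\]
with a single factor $2^{j|\fs|}$. Let $\|\psi\|_{(M)}$ be the usual increasing Schwartz seminorms. For a random tempered distribution $G$, we write $G=O_j(\alpha)$ if, for some fixed $M$,
\[
\|G(\psi_z^j)\|_j\lesssim2^{-j\alpha}\|\psi\|_{(M)}\qquad\text{for all }\psi\text{ and }z .
\]

\begin{proposition}\label{prop:multi}
Fix an averaging scale and a finite family $\cF$ of trees, stable under taking subtrees. Assume that
\begin{equation}\label{N}
\sup_z\|\partial^\ell\eta_{\fl,(j)}(z)\|_j\lesssim_\ell2^{j(|\ell|_\fs-|\fl|)},\qquad0\le j\le n .
\end{equation}
Assume also that every branched $T\in\cF$ with $r(T)\ge1$ satisfies one of the two conditions

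\noindent{\rm(H1)} $|T|>-\theta_k$ for all $1\le k\le r(T)$ with $r(T)-k$ even;

\noindent{\rm(H2)} $F_T^j-\E F_T^j=O_j(|T|)$ for $0\le j\le n$.

\noindent Then, for all $T\in\cF$,
\begin{equation}\label{multi}
F_T^j=O_j(|T|)\quad\text{for all }j\ge0,\qquad\text{and}\qquad|g(T^\fm)|\lesssim2^{-n|T^\fm|}.
\end{equation}
\end{proposition}

Condition (H2) will only serve in Theorem \ref{thm:iff}, for the borderline trees with two noises.

\subsection{Preliminary considerations}

Let $\Delta_i(C)=\{y:\ |y_v-y_\rho|\le C2^{-i}\text{ for all }v\}$. Note that $F_T^i$ is supported in such a set.

\begin{lemma}\label{lem:calc}
$(i)$ Let $G_t=O_j(\alpha_t)$, $1\le t\le s$, depend on disjoint sets of variables. Let $\Phi$ be a smooth random function of all these variables, with $\sup_y\|\partial^\ell\Phi(y)\|_j\lesssim_\ell2^{j(|\ell|_\fs-\alpha)}$. Then
\[
\Phi\cdot\textstyle\bigotimes_tG_t=O_j\big(\alpha+\sum_t\alpha_t+(s-1)|\fs|\big).
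\]
$(ii)$ Let $j\le i$, and let $G=O_i(\alpha)$ be supported in $\Delta_i(C)$. Let $\Psi$ be a smooth deterministic function such that, on $\Delta_i(2C)$,
\begin{equation}\label{crude}
|\partial^\ell\Psi(y)|\lesssim_\ell2^{i|\ell|_\fs}\,2^{j|\fs|}\jb{2^j(y_\rho-z)}^{-|\fs|-1}.
\end{equation}
Then $\|G(\Psi)\|_j\lesssim2^{-i\alpha}$.
\end{lemma}

\begin{proof}
$(i)$ Expand $\Phi\psi_z^j=2^{-j\alpha}\sum_pc_p\,(h_p)_z^j$ in the Hermite basis $(h_p)$. Integration by parts against the harmonic oscillator shows that, for every $N$, there is $M$ with $\|c_p\|_j\lesssim(1+|p|)^{-N}\|\psi\|_{(M)}$. Each $h_p$ is a tensor product of Hermite functions $h_{p_t}$, whose seminorms grow polynomially in $p$, and $(h_p)_z^j=2^{-j(s-1)|\fs|}\bigotimes_t(h_{p_t})_z^j$. It remains to apply $(b)$ and to sum over $p$.

$(ii)$ Multiply $\Psi$ by a smooth cut-off equal to $1$ near $\Delta_i(C)$, and by the partition of unity $\varrho(2^i(y_\rho-x))$, $x\in\bL_i$. The piece indexed by $x$ has the form $2^{(j-i)|\fs|}\jb{2^j(x-z)}^{-|\fs|-1}\psi_x^i$, with $\psi$ in a bounded set of test functions. The sum over $x$ of these prefactors is bounded, and we conclude with $(a)$.
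\end{proof}

We will also use Taylor's formula in the following form. Let $h$ be smooth with polynomially bounded derivatives, and let $\varsigma\in\mathbb N$ and $0<\lambda\le1$. Then
\begin{equation}\label{taylor}
h(\lambda y)-\sum_{|\ell|_\fs<\varsigma}\frac{\partial^\ell h(0)}{\ell!}(\lambda y)^\ell=O(\lambda^\varsigma),
\end{equation}
together with all derivatives in $y$, and with constants that grow polynomially in $y$. Indeed, this is the Taylor expansion of the smooth function $\lambda\mapsto h(\lambda y)$.

\subsection{Proof of Proposition \ref{prop:multi}}

We prove the two bounds in \eqref{multi} together, by induction on the number of edges.

\medskip\noindent
\textit{Step 1: Elementary cases.} Consider a term of $F_T^j$ in which $A$ contains only kernel edges, and suppose that $|g(S^\fm)|\lesssim2^{-j|S^\fm|}$ for its components $S$. Test it against $\psi_z^j$, in the edge variables. Each $L_S$ costs a factor $2^{-j|S|}$. Each $J_e^j$ costs a factor $2^{-j|e|}$, after integration by parts, since $\|K_\ft^j\|_{L^1}\lesssim2^{-j|\ft|}$. So this term is $O_j(|T|)$.

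Recall that $g$ is supported on negative degrees. If $r(T)=0$, the counterterms are fixed constants, and \eqref{multi} follows. If $j>n$, all the terms in which $A$ contains a noise edge vanish, and the induction hypothesis gives
\begin{equation}\label{init}
F_T^j-L_T=O_j(|T|),\qquad j>n .
\end{equation}

Suppose next that a single edge $e$ leaves the root. Then $g$ vanishes on all the subtrees that contain $e$. If $e$ is a kernel edge and $S$ is the tree above it, then $F_T^j=J_e^jF_S^j$. Integrating in $y_\rho$ first, we get $F_T^j(\psi_z^j)=2^{-j|e|}F_S^j(\tilde\psi_z^j)$, where the seminorms of $\tilde\psi$ are controlled by those of $\psi$. The induction hypothesis applies.

If $e$ is a noise edge, then $F_T^j=\sum_{i=j}^n\partial^{\fe(e)}\eta_{\fl,(i)}$. For $i\ge1$, the spectrum of $\eta_{(i)}$ lies in $\{|\zeta|\ge2^i\}$. In the $i$-th term, we may thus replace $\psi_z^j$ by $\psi_z^j-\chi_{i-2}*\psi_z^j$, whose $L^1$ norm is $O(2^{-N(i-j)})$ for every $N$. The claim then follows from \eqref{N}.

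\medskip\noindent
\textit{Step 2: Decomposition of a branched tree.} Let $T$ be branched, with $r(T)\ge1$. Set $G^i=F_T^i-F_T^{i+1}$ for $i<n$ and $G^n=F_T^n-L_T$, so that
\[
F_T^j=L_T+\sum_{i=j}^nG^i,\qquad j\le n .
\]
By \eqref{flow}, $F_T^i-F_T^{i+1}$ is a sum over $A\neq\emptyset$, and all the components involved have fewer edges than $T$. If $A$ contains $s-1$ kernel edges, there are $s$ components. By \eqref{ker}, \eqref{N} and $(b)$, the function $\Phi=\prod_{e\in A}(J_e^i-J_e^{i+1})$ satisfies the assumption of Lemma \ref{lem:calc}$(i)$ with $\alpha=\sum_{e\in A}|e|-(s-1)|\fs|$. Moreover, $O_{i+1}(|S|)$ implies $O_i(|S|)$. Using \eqref{init} when $i=n$, we obtain
\begin{equation}\label{Gi}
G^i=O_i(|T|),\qquad0\le i\le n .
\end{equation}

Let $\varsigma$ be the least integer $\ge0$ such that $|T|+\varsigma>0$. Below, $\fm$ runs over the decorations with $\fm(\rho)=0$ and $|\fm|_\fs<\varsigma$. Since $|T|\notin\Z$, these are exactly the ones for which $T^\fm\in\cT_-$. Introduce the covariant fields and the constants
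\[
Y_\fm^i=\chi_i*G^i\big[(y-y_\rho)^\fm\big],\qquad c_\fm^i=\overline\E\,Y_\fm^i .
\]
As $G^i$ is supported in some $\Delta_i(C)$, \eqref{Gi} yields
\begin{equation}\label{Yi}
|c_\fm^i|\le\sup_z\|Y_\fm^i(z)\|_i\lesssim2^{-i|T^\fm|}.
\end{equation}
Condition \eqref{center} means that $g(T^\fm)=-\sum_{i=0}^nc_\fm^i$. This proves the bound on $g(T^\fm)$. By Step 1, it also proves the bound on $F_T^j$ for $j>n$.

Now let $j\le n$ and $\Psi=\psi_z^j$. Set $\Psi_\fm(x)=\partial^\fm\Psi(x,\dots,x)/\fm!$. This function has the form $2^{j|\fm|_\fs}\varphi_j(z-x)$, with $\varphi$ a Schwartz function controlled by $\psi$. Set also
\[
\Psi^i(y)=\Psi(y)-\sum_\fm(y-y_\rho)^\fm\,(\chi_i*\Psi_\fm)(y_\rho).
\]
Then
\[
F_T^j(\Psi)=\sum_{i=j}^nG^i(\Psi^i)+\sum_\fm\Big(g(T^\fm)+\sum_{i=j}^nc_\fm^i\Big)\int\Psi_\fm+\sum_\fm\sum_{i=j}^n\int\Psi_\fm\,(Y_\fm^i-c_\fm^i)=:\mathbb I+\mathbb{II}+\mathbb{III}.
\]

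\medskip\noindent
\textit{Step 3: Conclusion.} All the constants below are controlled by a seminorm of $\psi$.

\smallskip\noindent
\textit{Treatment of $\mathbb I$.} All the moments of $\chi$ of positive order vanish. So replacing $\chi_i*\Psi_\fm$ by $\Psi_\fm$ creates a relative error $O(2^{-N(i-j)})$, for every $N$. What remains of $\Psi^i$ is a Taylor remainder in the variables $y_v-y_\rho$. By \eqref{taylor} with $\lambda=2^{j-i}$, the function $2^{\varsigma(i-j)}\Psi^i$ satisfies \eqref{crude}. Hence
\[
\|\mathbb I\|_j\lesssim\sum_{i\ge j}2^{-\varsigma(i-j)}2^{-i|T|}\lesssim2^{-j|T|}.
\]

\smallskip\noindent
\textit{Treatment of $\mathbb{II}$.} The bracket equals $-\sum_{i<j}c_\fm^i$. It is $O(2^{-j|T^\fm|})$ by \eqref{Yi}, because $|T^\fm|<0$. Thus $|\mathbb{II}|\lesssim2^{-j|T|}$.

\smallskip\noindent
\textit{Treatment of $\mathbb{III}$.} The function $\E Y_\fm^i-c_\fm^i$ is $\bL_n$-periodic and has mean zero. Expanding it in a Fourier series, we see that testing it against $\varphi_j(z-\cdot)$ gains a factor $\sum_{p\in\Z^D\setminus\{0\}}|\widehat\varphi(2^{n-j}p)|\lesssim2^{-N(i-j)}$, for every $N$. So $|\E\,\mathbb{III}|\lesssim2^{-j|T|}$, and altogether $\E F_T^j=O_j(|T|)$. Under (H2), this ends the proof.

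Under (H1), we apply $(c)$ and \eqref{Yi} to each chaos $k\ge1$ that occurs:
\[
\|\mathbf P_k\mathbb{III}\|_j\lesssim\sum_\fm\sum_{i\ge j}2^{j|\fm|_\fs}\,2^{-\theta_k(i-j)}\,2^{-i(|T|+|\fm|_\fs)}\lesssim2^{-j|T|},
\]
since $|T|+\theta_k>0$. \qed

\section{Construction of the model}\label{sec:model}

Fix $\gamma>0$, and let $\cF$ be the finite set of all subtrees of trees of degree less than $\gamma$, with polynomial decorations removed. We call $\kappa>0$ \emph{small} if raising all the noise degrees by $\kappa$ does not change the integer part of $|T|$ for any $T\in\cF$. Such a change affects neither the counterterms nor the recentering of these trees.

\begin{proposition}\label{prop:model}
Let $\eta,\eta'$ be two families of fields as in Section \ref{sec:multi}, and let $Z,Z'$ be their models, centered by \eqref{center}. Let $\delta>0$, and let $\kappa$ be small. Suppose that the assumptions of Proposition \ref{prop:multi} hold with the noise degrees raised by $\kappa$, whenever each noise edge carries any one of $\eta_\fl$, $\eta'_\fl$ and $\delta^{-1}(\eta_\fl-\eta_\fl')$. Then, for all $p\ge1$ and every compact set $\fK$,
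\[
\E\|Z\|_{\gamma,\fK}^p\lesssim1\qquad\text{and}\qquad\E\|Z;Z'\|_{\gamma,\fK}^p\lesssim\delta^p .
\]
\end{proposition}

Letting the edges carry different fields simply amounts to splitting each noise type into three types of the same degree.

\subsection{A formula for the recentered trees}

Let $\tau=T^\fn$. For a kernel edge $e$, let $\tau_e$ be the decorated tree above $e$, and set $\alpha_e=|e|+|\tau_e|$. Let $P_{x,e}$ be the Taylor polynomial at $x$ of $\partial^{\fe(e)}K_\ft*\Pi_x\tau_e$, restricted to the terms with $|\ell|_\fs<\alpha_e$. For a noise edge, set $\alpha_e=|e|$ and $P_{x,e}=0$.

An admissible model satisfies $\Pi_x=\PPi R_x$, where $R_x$ is multiplicative, fixes the noises, and
\begin{equation}\label{recenter}
R_xX^\ell=(X-x)^\ell,\qquad R_x\cI_e(\tau_e)=\cI_e(R_x\tau_e)-P_{x,e}(X)
\end{equation}
(see \cite[Section 6]{BHZ} or \cite[Section 2]{HS}). Here $\cI_e$ is the abstract integration along $e$. Define the smooth functions
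\[
f_{x,e}^j=\partial^{\fe(e)}(K_\ft-K_\ft^j)*\Pi_x\tau_e-P_{x,e}\qquad\text{or}\qquad f_{x,e}^j=\partial^{\fe(e)}(\eta_\fl-\eta_\fl^j),
\]
according to the type of $e$. For a subtree $S$ containing the root, let $\partial S$ be the set of edges outside $S$ that leave a node of $S$.

\begin{lemma}\label{lem:cut}
For every $j\ge0$, with a sum over the subtrees $S$ containing the root,
\begin{equation}\label{cut}
\Pi_x\tau=\sum_SF_S^j\Big[\prod_{v\in S}(y_v-x)^{\fn(v)}\prod_{e\in\partial S}f_{x,e}^j(y_{e_-})\Big].
\end{equation}
\end{lemma}

\begin{proof}
For $j=0$, we have $f_{x,e}^0=-P_{x,e}$. The formula is then obtained by iterating \eqref{recenter} and applying Lemma \ref{lem:Pi}.

For general $j$, start from the formula for $j=0$, with summation variable $S'$. Expand $F_{S'}^0$ in terms of the $F^j$ by \eqref{flow}. Group the pairs $(S',A)$ according to the component $S$ of $S'\setminus A$ that contains the root. Each $e\in\partial S$ either lies outside $S'$, and then contributes $-P_{x,e}$, or belongs to $A$. In the second case, a noise edge contributes $J_e-J_e^j$. For a kernel edge, the part of $(S',A)$ above $e$ is arbitrary. Summing over it gives back $\Pi_x\tau_e(y_{e_+})$, by \eqref{flow} and the case $j=0$, and this function is integrated against $J_e-J_e^j$. For both kinds of edges, the contributions add up to $f_{x,e}^j$.
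\end{proof}

\subsection{Proof of Proposition \ref{prop:model}}

We write $\cM$ for a random constant whose moments are all bounded uniformly in $n$. It may change from line to line, as may the integer $M$, and both may depend on the order of the derivatives involved. Steps 1 and 2 apply to any assignment of the three fields to the noise edges.

\medskip\noindent
\textit{Step 1: Pathwise bounds.} Let $S\in\cF$ contain a noise. By Proposition \ref{prop:multi}, property $(a)$ and hypercontractivity,
\[
\|F_S^j(\psi_x^j)\|_{L^p(\Omega)}\lesssim2^{-j(|S|+\kappa)}\|\psi\|_{(M)} .
\]
Every $\psi_x^j$ with $x\in\fK$ can be written as $\tilde\psi_{x'}^j$, where $x'$ is one of $O(2^{j|\fs|})$ points of $\bL_j$ and $\tilde\psi$ has comparable seminorms. Expand $\tilde\psi$ in Hermite functions. For each of them, bound the supremum over $(j,x')$ by an $\ell^p$ sum, with $p\kappa>|\fs|$. Since the Hermite coefficients decay rapidly, we get
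\begin{equation}\label{path}
|F_S^j(\psi_x^j)|\le\cM\,2^{-j|S|}\|\psi\|_{(M)}\qquad\text{for all }j\ge0,\ x\in\fK\text{ and }\psi .
\end{equation}
If $S$ has no noise, this is just \eqref{multi}. In the same way, \eqref{N} and Sobolev's inequality on each cell of $\bL_i$ give
\begin{equation}\label{path-noise}
|\partial^\ell\eta_{\fl,(i)}(y)|\le\cM\,\jb y\,2^{i(|\ell|_\fs-|\fl|)}\qquad\text{for all }i\text{ and }y .
\end{equation}

\medskip\noindent
\textit{Step 2: Bounds on $\Pi$.} We show by induction on the number of edges that, for $T\in\cF$ and $\tau=T^\fn$,
\begin{equation}\label{Pi-bound}
|\Pi_x\tau(\varphi_x^j)|\le\cM\,2^{-j|\tau|}\|\varphi\|_{(M)}\qquad\text{for all }j\ge0,\ x\in\fK\text{ and }\varphi .
\end{equation}
It is enough to prove that, for every edge $e$,
\begin{equation}\label{f-bound}
|\partial^\ell f_{x,e}^j(y)|\le\cM\,2^{j(|\ell|_\fs-\alpha_e)}\jb{2^j(y-x)}^M .
\end{equation}
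Indeed, test \eqref{cut} against $\varphi_x^j$ and insert a cut-off equal to $1$ near the support of $F_S^j$. By \eqref{f-bound}, the term indexed by $S$ becomes $2^{-j(|\tau|-|S|)}F_S^j(\psi_x^j)$, where each seminorm of $\psi$ is at most $\cM$ times a seminorm of $\varphi$. So \eqref{path} applies.

For a noise edge, \eqref{f-bound} follows by summing \eqref{path-noise} over $i<j$, since $|\fl|<0$.

For a kernel edge, set $v_i=\partial^{\fe(e)}K_{\ft,i}*\Pi_x\tau_e$. By \eqref{ker} and the induction hypothesis,
\[
|\partial^\ell v_i(y)|\le\cM\,2^{i(|\ell|_\fs-\alpha_e)}\jb{2^i(y-x)}^M .
\]
If $P_i$ is the Taylor polynomial of $v_i$ at $x$, in degrees less than $\alpha_e$, then
\[
f_{x,e}^j=\sum_{i<j}(v_i-P_i)-\sum_{i\ge j}P_i .
\]
In the second sum, the coefficient of $(y-x)^\ell$ is bounded by $\cM2^{j(|\ell|_\fs-\alpha_e)}$, because $|\ell|_\fs<\alpha_e$. For the first sum, suppose that $\tau_e$ contains a noise, so that $\alpha_e\notin\Z$. Apply \eqref{taylor} in the variable $2^j(y-x)$, with $\lambda=2^{i-j}$ and $\varsigma$ the least integer $\ge0$ larger than $\alpha_e$. Since $\sum_{i<j}2^{-i\alpha_e}2^{\varsigma(i-j)}\lesssim2^{-j\alpha_e}$, we obtain \eqref{f-bound}.

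If $\tau_e$ has no noise, then $\Pi_x\tau_e$ is a fixed polynomial in $y-x$. By the induction hypothesis, its monomials have degree at least $|\tau_e|$. Likewise, $\partial^{\fe(e)}K_\ft*\Pi_x\tau_e-P_{x,e}$ is a fixed polynomial in $y-x$, with monomials of degree at least $\alpha_e$. Both this polynomial and $K_\ft^j*\partial^{\fe(e)}\Pi_x\tau_e$ satisfy \eqref{f-bound}, and their difference is $f_{x,e}^j$. This proves \eqref{Pi-bound}.

\medskip\noindent
\textit{Step 3: Conclusion.} By \eqref{F}, \eqref{center} and \eqref{recenter}, $\Pi_x\tau$ is linear in the field carried by each noise edge. We replace $\eta$ by $\eta'$ one edge at a time. This expresses $\Pi_x\tau-\Pi'_x\tau$ as $\delta$ times a sum of $r(T)$ terms, each of which is covered by Step 2. So $\Pi-\Pi'$ satisfies \eqref{Pi-bound} with $\delta\cM$ in place of $\cM$.

The bounds on $\Gamma$ follow by the usual induction. The map $\Gamma_{xy}$ is multiplicative, and it is explicit on polynomials and noises. Moreover, $\Gamma_{xy}\cI_e(\tau_e)=\cI_e(\Gamma_{xy}\tau_e)+\sum_{|\ell|_\fs<\alpha_e}p_\ell X^\ell$, where
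\[
\sum_\ell p_\ell\,(\cdot-x)^\ell=\Pi_y\cI_e(\tau_e)-\Pi_x\cI_e(\Gamma_{xy}\tau_e).
\]
Test this identity at scale $\min(|x-y|,1)$ against functions dual to the monomials. By \eqref{Pi-bound} and the bound on $\Gamma_{xy}\tau_e$, we get $|p_\ell|\le\cM|x-y|^{\alpha_e-|\ell|_\fs}$. Subtracting the identities for $Z$ and $Z'$ gives the same bound for $p_\ell-p'_\ell$, with $\delta\cM$.

Finally, the norms of \cite{Ha} use test functions of class $\mathcal C^N$, where $-N$ lies below the lowest degree $\alpha_{\min}$. Such a function is a sum over $i\ge0$ of smooth bumps at scale $2^{-i}$, with total mass $O(2^{-iN})$. By the relation $\Pi_x=\Pi_y\Gamma_{yx}$ and the above bounds on a neighborhood of $\fK$, these bumps cost at most an extra factor $2^{-i\alpha_{\min}}$. The series converges, and the proof is complete. \qed

\section{General Gaussian noise}\label{sec:general}

It remains to build averaging scales. We first reduce this task to a question about non-negative sequences.

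\subsection{Preliminary considerations}

Let $\bG=\Z^D$ if $\bL=\R^D$, and $\bG=\Z^D/2^n\Z^D$ if $\bL=\bL_n$. In the second case, the size of an element is that of its representative in $\mathcal D_n=2^n[-\frac12,\frac12)^D$. Let $\cQ_j$ be the partition of $\bG$ into the boxes $2^j(q+[0,1)^D)$, $q\in\Z^D$, with $j\le n$ in the second case.

On the complexified first chaos $\mathcal H$, Stone's theorem gives $U_x=\int e_\zeta(x)\,E(d\zeta)$. Hence $\mathcal H=\bigoplus_{q\in\bG}\mathcal H_q$, where $\mathcal H_q$ corresponds to the frequencies whose integer part represents $q$. The \emph{profile} of $h\in\mathcal H^{\otimes k}$ is the function $\pi_h$ on $\bG^k$ such that $\pi_h(q_1,\dots,q_k)$ is the squared norm of the component of $h$ in $\mathcal H_{q_1}\otimes\dots\otimes\mathcal H_{q_k}$. The profile of a multiple integral $I_k(h)$, with $h$ symmetric, is that of $h$. We write $q_J=\sum_{t\in J}q_t$ and
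\[
\omega_j(q)=\jb{2^{-j}(q_1+\dots+q_k)}^{-M}.
\]

\begin{lemma}\label{lem:profile}
For $0\le j\le n$, let $[\cdot]_j$ be a $[0,\infty]$-valued functional on the non-negative functions on $\bG^k$, $k\ge1$. Assume that it is monotone, subadditive, positively homogeneous, invariant under permutations of the variables, and lower semicontinuous for pointwise convergence. Assume also that, for $j\le i\le n$:

\noindent$(A)$ $\sum\pi\le[\pi]_j\le[\pi]_i$;

\noindent$(B)$ summing out a variable does not increase $[\cdot]_j$, and $[\pi\otimes\pi']_j\lesssim[\pi]_j[\pi']_j$;

\noindent$(C)$ for $M$ large enough, $[\omega_j\pi]_j\lesssim2^{-2\theta_k(i-j)}[\pi]_i$ for all $\pi$ on $\bG^k$.

\noindent Then $\|I_k(h)\|_j:=[\pi_h]_j^{1/2}$ defines an averaging scale with exponents $(\theta_k)$.
\end{lemma}

\begin{proof}
For $0<t<1$, we have $\pi_{h+h'}\le t^{-1}\pi_h+(1-t)^{-1}\pi_{h'}$. Optimizing in $t$ gives the triangle inequality for $h\mapsto[\pi_h]_j^{1/2}$. In particular, symmetrization does not increase this norm. Lower semicontinuity and $(a)$ are clear.

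By the product formula, $I_k(h)I_{k'}(h')$ is a linear combination of multiple integrals of the contractions $h\otimes_sh'$. By Cauchy--Schwarz,
\[
\pi_{h\otimes_sh'}(q,q')\le\sum_{p\in\bG^s}\pi_h(q,p)\sum_{p\in\bG^s}\pi_{h'}(q',p).
\]
So $(b)$ follows from $(A)$ and $(B)$.

For $(c)$, suppose first that $\bL=\R^D$. The kernel of $\varphi_j*Y(z)$ is that of $Y(z)$, multiplied by $\widehat\varphi(2^{-j}\zeta)$, where $\zeta=\zeta_1+\dots+\zeta_k$. If $\bL=\bL_n$, then $\varphi_j*Y(z)$ is the average over $z'\in\square_n$ of
\[
2^{-n|\fs|}\sum_{x\in\bL_n}\varphi_j(z-z'-x)\,U_xY(z').
\]
By Poisson's formula, this operation multiplies the kernel of $Y(z')$ by a function of modulus at most $\sum_{p\in2^n\Z^D}|\widehat\varphi(2^{-j}(\zeta+p))|$. In both cases the profile is multiplied by at most a constant times $\omega_j$, and $(C)$ applies.
\end{proof}

\subsection{The norms}

For the rest of this section, $\bL=\R^D$ and $\theta>0$ is fixed. We view $\pi$ as a measure on $(\Z^D)^k$, and set $N_0(\pi)=\sum\pi$ and
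\begin{align*}
N_1(\pi)&=\max_t\ \sup_{l\ge0}\ 2^{-\theta l}\Big(\sum_{Q\in\cQ_l}\pi(q_t\in Q)^2\Big)^{1/2},\\
N_2(\pi)&=\max_{|J|\ge2}\ \sup_{l\ge0}\ 2^{-2\theta l}\sup_{Q\in\cQ_l}\pi(q_J\in Q),\\
N_3(\pi)&=\max_{J\ne\emptyset,\ t\notin J}\ \sup_{l,l'\ge0}\ 2^{-\theta(l+l')}\Big(\sum_{Q\in\cQ_l}\ \sup_{Q'\in\cQ_{l'}}\pi(q_t\in Q,\ q_J\in Q')^2\Big)^{1/2},
\end{align*}
with $N_2=N_3=0$ when $k=1$. The quantity $N_2$ controls the gain from averaging. We need $N_1$ to bound $N_2$ for a product, and $N_3$ to recover $N_1$ after averaging. The point of the next lemma is that this list closes.

We say that $\pi$ \emph{lives above $j$} if $|q_t|\ge2^j-1$ for all $t$, on the support of $\pi$. In this case we set
\[
[\pi]_j=N_0(\pi)+2^{\theta j}N_1(\pi)+2^{2\theta j}\big(N_2(\pi)+N_3(\pi)\big),
\]
and otherwise $[\pi]_j=\infty$.

\begin{lemma}\label{lem:norm1}
These functionals satisfy the assumptions of Lemma \ref{lem:profile}, with $\theta_1$ arbitrarily large and $\theta_k=\theta$ for $k\ge2$. Moreover, if $\nu,\nu'$ are functions of one variable that live above $j$, then for $M$ large enough
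\begin{equation}\label{two}
[\omega_j\cdot(\nu\otimes\nu')]_j\lesssim2^{2\theta j}N_1(\nu)N_1(\nu').
\end{equation}
\end{lemma}

\begin{proof}
Only the tensor bound in $(B)$, property $(C)$ and \eqref{two} require an argument. We will use repeatedly that a translate of a box of $\cQ_l$, or the difference of two such boxes, is covered by $O(1)$ boxes of $\cQ_l$.

\smallskip\noindent
\textit{Tensor products.} Assume that $[\pi]_j=[\pi']_j=1$. The bounds on $N_0$ and $N_1$ of $\pi\otimes\pi'$ are immediate.

Consider $N_2$. If $J$ contains at least two variables of one factor, we freeze the variables of the other factor, and use $N_2$ for the first one and $N_0$ for the second. Otherwise $J=\{t,t'\}$, with one variable in each factor. Then, for $Q_0\in\cQ_l$, Cauchy--Schwarz gives
\begin{equation}\label{CS}
(\pi\otimes\pi')(q_J\in Q_0)\le\sum_{Q\in\cQ_l}\pi(q_t\in Q)\,\pi'(q_{t'}\in Q_0-Q)\lesssim2^{2\theta l}N_1(\pi)N_1(\pi').
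\end{equation}

Consider $N_3$, with $t$ a variable of $\pi$, say. If $J$ contains a variable of $\pi$, we freeze the variables of $\pi'$ and get a bound by $N_3(\pi)N_0(\pi')$, up to a constant. Otherwise the measure factorizes as $\pi(q_t\in Q)\,\pi'(q_J\in Q')$. In this case $\pi'(q_J\in Q')\le2^{\theta(l'-j)}$. This follows from the bound on $N_1(\pi')$ if $|J|=1$, and from those on $N_0(\pi')$ and $N_2(\pi')$ if $|J|\ge2$, since $\min(1,x^2)\le x$. We conclude with the bound on $N_1(\pi)$.

\smallskip\noindent
\textit{Averaging.} If $k=1$ and $\pi$ lives above $i$, then $\omega_j\lesssim2^{-M(i-j)}$ on its support, which gives $(C)$.

Let $k\ge2$, and let $\pi$ live above $j$. Fix $Q_0\in\cQ_j$ and set $\tilde\pi=\pi\1_{\{q_1+\dots+q_k\in Q_0\}}$. Then $N_0(\tilde\pi)\le2^{2\theta j}N_2(\pi)$, while $N_2$ and $N_3$ do not increase. We turn to $N_1(\tilde\pi)$. If $l\le j$, the condition $q_t\in Q\in\cQ_l$ confines the sum of the other variables to $O(1)$ boxes of $\cQ_j$. These values of $l$ therefore contribute at most a constant times $2^{\theta j}N_3(\pi)$. The values $l>j$ contribute at most $2^{-\theta j}N_0(\tilde\pi)$. Summing over $Q_0$ against the decay of $\omega_j$, we obtain
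\begin{equation}\label{key}
[\omega_j\pi]_j\lesssim2^{2\theta j}\big(N_2(\pi)+N_3(\pi)\big).
\end{equation}
The right-hand side is at most $2^{-2\theta(i-j)}[\pi]_i$, which proves $(C)$. Finally, \eqref{two} follows from \eqref{key}, \eqref{CS} and the obvious bound $N_3(\nu\otimes\nu')\le N_1(\nu)N_1(\nu')$.
\end{proof}

The energy \eqref{energy} enters as follows. Given a measure $\lambda$ and an exponent $\bar\beta$, set $\nu_\lambda(q)=\jb q^{\theta-2\bar\beta}\lambda(q+[0,1)^D)$. Keeping in \eqref{energy} only the pairs that lie in a common box of side $2^l$, we see that
\begin{equation}\label{N1}
N_1(\nu_\lambda)\lesssim\cE_{\bar\beta,\theta}(\lambda)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:base}
Let $\eta$ be a covariant field in the first chaos whose spectral measure is at most $C_M\jb{2^{-n}\zeta}^{-M}\lambda(d\zeta)$ for every $M$, where $\cE_{\bar\beta,\theta}(\lambda)\lesssim1$. Then $\eta$ satisfies \eqref{N} with degree $-\bar\beta$.
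\end{lemma}

\begin{proof}
The profile $\pi$ of $\partial^\ell\eta_{(j)}(z)$ lives above $j$. On its support, $\jb q\asymp2^j\jb{2^{-j}q}$. Hence, for every $M$,
\[
\pi(q)\lesssim2^{j(2|\ell|_\fs+2\bar\beta-\theta)}\jb{2^{-j}q}^{-M}\nu_\lambda(q).
\]
Since $\nu_\lambda(Q)\le2^{\theta j}N_1(\nu_\lambda)$ for $Q\in\cQ_j$, both $N_0(\pi)$ and $2^{\theta j}N_1(\pi)$ are $O(2^{2j(|\ell|_\fs+\bar\beta)})$, by \eqref{N1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}\label{sec:proof-gen}

Fix $\gamma$ and a small $\kappa\le\frac12$ such that $\bar\beta_\fl:=-|\fl|-\kappa\ge\beta_\fl+\kappa$. Let $\eta$ be given by a filter $m$ at level $n$, and $\eta'$ by a filter $m'$ at level $n'\le n$. Set
\begin{equation}\label{delta}
h=|m(2^{-n}\cdot)-m'(2^{-n'}\cdot)|,\qquad\delta=\max_\fl\cE_{\bar\beta_\fl,\theta}(h\mu_\fl)^{1/4}.
\end{equation}
We may assume that $\delta>0$. Lemma \ref{lem:base} applies to $\eta_\fl$ and $\eta'_\fl$ with $\lambda=\mu_\fl$. It also applies to $\delta^{-1}(\eta_\fl-\eta'_\fl)$ with $\lambda=\delta^{-2}h\mu_\fl$, the remaining factor $h$ providing the decay. Condition (H1) holds by assumption, because $\theta_1$ is arbitrary and raising the degrees only helps. By Proposition \ref{prop:model}, the two models are at distance $O(\delta)$ in every $L^p(\Omega)$.

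Finally, $h(\zeta)\lesssim(2^{-n'}\jb\zeta)^{2\kappa}$, and so $\delta^4\lesssim2^{-4\kappa n'}\max_\fl\cE_{\beta_\fl,\theta}(\mu_\fl)$. The models thus form a Cauchy sequence with a geometric rate, and the limit does not depend on the filter. \qed

\subsection{Proof of Theorem \ref{thm:iff}}

The implication $(ii)\Rightarrow(iii)$ is trivial.

\medskip\noindent
\textit{Step 1: Sufficiency.} Let $\beta\in(2-\frac\varepsilon4,2)$ be irrational. Take $\kappa$ small, with $\bar\beta:=\beta-\kappa>2-\frac\varepsilon4$, and set $\theta=2\bar\beta-2$. Then $2\bar\beta-\theta=2$ and $2\theta>4-\varepsilon$. Since $\mu$ is symmetric and $2\jb\zeta^{-2}\jb{\zeta'}^{-2}\le\jb\zeta^{-4}+\jb{\zeta'}^{-4}$, condition \eqref{dalang} gives $\cE_{\bar\beta,\theta}(\mu)<\infty$.

We argue as in Section \ref{sec:proof-gen}. The number $\delta$ in \eqref{delta} now tends to $0$ as $n,n'\to\infty$, by dominated convergence. It only remains to check (H1) or (H2), with noise degree $-\bar\beta$. By \eqref{count}, (H1) holds unless $r(T)=2$ and $\df(T)=0$. This leaves the trees
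\[
\Xi\,\cI(\Xi)\qquad\text{and}\qquad\partial_a\cI(\Xi)\,\partial_{a'}\cI(\Xi),
\]
with any noise labels. Their degree is exactly $-\theta$, and we verify (H2) for them.

These trees have no strict subtree in $\cT_-$. So $F_T^j-\E F_T^j$ is the second chaos component of $\prod_eJ_e^j$. Its kernel, once tested against $\psi_z^j$, is the function $a(\zeta_1,\zeta_2)$ obtained by replacing the two truncated noises with $e_{\zeta_1}$ and $e_{\zeta_2}$. Write $\psi$ as a Fourier integral in the edge variables, with dual variables $p$. The kernel edge $e$ below the $t$-th noise produces the Fourier transform of $\partial^{\fe(e)}K^j$ at $\zeta_t+2^jp_e$. By \eqref{ker}, this is $O\big((2^j+|\zeta_t+2^jp_e|)^{-|e|}\big)$. Up to a phase, the integral in $y_\rho$ produces a Schwartz function of $(p,2^{-j}(\zeta_1+\zeta_2))$. Using $2^j+|\zeta|\le(2^j+|\zeta'|)\jb{2^{-j}(\zeta\pm\zeta')}$, we get for both trees and every $M$
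\[
|a(\zeta_1,\zeta_2)|\lesssim\jb{\zeta_1}^{-1}\jb{\zeta_2}^{-1}\jb{2^{-j}(\zeta_1+\zeta_2)}^{-M},
\]
with a constant controlled by a seminorm of $\psi$.

Before symmetrization, the profile is therefore at most a constant times $\omega_j\cdot(\nu\otimes\nu')$. Here $\nu,\nu'$ are the restrictions to $\{|q|\ge2^j-1\}$ of the functions $\nu_\lambda$ attached to the two fields. By \eqref{two} and \eqref{N1}, $F_T^j-\E F_T^j=O_j(-\theta)$. This is (H2).

\medskip\noindent
\textit{Step 2: Necessity.} By hypercontractivity and the Paley--Zygmund inequality, a variable $Y$ of chaos order at most $k$ satisfies
\begin{equation}\label{PZ}
\mathbb P\big(|Y|\ge\tfrac12\|Y\|_{L^2}\big)\ge c_k>0 .
\end{equation}
Fix a test function with $|\widehat\varphi|\ge\frac12$ on $\{|\zeta|\le1\}$. By \eqref{PZ}, assertion $(iii)$ implies that $\|\Pi_0^n\tau(\varphi_j)\|_{L^2}\lesssim2^{-j|\tau|}$, uniformly in $n$ and $j$.

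For $\tau=\Xi_1$, Fatou's lemma gives $\mu(|\zeta|\le2^j)\lesssim2^{2\beta j}$. Since $\beta<2$ and $|\widehat K(\zeta)|\lesssim\jb\zeta^{-2}$, the variables $K*\xi_1^n(0)$ are bounded in $L^2$. For $\tau=\Xi_2\cI(\Xi_1)$, we have
\[
\xi_2^n\,(K*\xi_1^n)+g_n'(\tau)=\Pi_0^n\tau+(K*\xi_1^n)(0)\,\xi_2^n .
\]
Tested against $\varphi_j$, the right-hand side is $O(2^{\beta j})$ in $L^2$. By independence and Fatou's lemma,
\[
\iint_{|\zeta+\zeta'|\le2^j}|\widehat K(\zeta)|^2\,\mu(d\zeta)\mu(d\zeta')\lesssim2^{2\beta j}.
\]
Now $(\partial_t-\Delta)K-\delta_0$ is smooth and compactly supported, so that $|\widehat K(\zeta)|\asymp\jb\zeta^{-2}$ outside a compact set. For $\zeta$ in this compact set, we use the bound on $\mu$ instead. The last display thus holds with $\jb\zeta^{-4}$ in place of $|\widehat K(\zeta)|^2$. Summing over $j$ gives \eqref{dalang} for $\varepsilon<4-2\beta$. \qed

\section{Noise discretization in the fractional case}\label{sec:frac}

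We now assume \eqref{typeH}. We need norms that distinguish between the chaoses and that remain available when $\bL=\bL_n$. In the latter case, $w$ is evaluated at representatives in $\mathcal D_n$. We extend $w$ to $\bG^k$ as a product, write $w(Q)=\sum_{q\in Q}w(q)$, and set
\[
[\pi]_j=\sum_{Q\in\cQ_j^k}w(Q)\,\max_Q\frac\pi w .
\]
Note that $w(\{|q|\le R\})\asymp R^{2\beta_H}$ for $R\ge1$ (and $R\lesssim2^n$ in the lattice case).

\begin{proposition}\label{prop:norm2}
For both choices of $\bL$, these functionals satisfy the assumptions of Lemma \ref{lem:profile}, with any exponents $\theta_k<\theta_k(H)$.
\end{proposition}

\begin{proposition}\label{prop:alias}
Consider either of the following situations, at level $n$:

\noindent$(i)$ $\bL=\R^D$, and $\eta,\eta'$ are given by two filters;

\noindent$(ii)$ $\bL=\bL_n$, $\eta$ is given by \eqref{grid}, and $\eta'$ by the filter $\1_{[-1/4,1/4]^D}$.

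\noindent Then, for $0\le j\le n$ and all $z$,
\[
\|\partial^\ell\eta'_{(j)}(z)\|_j+2^{(n-j)/2}\,\|\partial^\ell(\eta-\eta')_{(j)}(z)\|_j\lesssim_\ell2^{j(|\ell|_\fs+\beta_H)} .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:norm2}}

The general properties and $(A)$ are immediate, and $[\pi\otimes\pi']_j=[\pi]_j[\pi']_j$. For $q\in Q$, we have $\sum_p\pi(q,p)\le w(q)\sum_{P\in\cQ_j}w(P)\max_{Q\times P}(\pi/w)$, which completes $(B)$.

On each element of $\cQ_j^k$, the function $\omega_j$ is comparable to a constant. So $(C)$ reduces to the bound
\begin{equation}\label{resonance}
\sum_{q\in Q}\omega_j(q)\,w(q)\lesssim2^{-2\theta_k(i-j)}\,w(Q),\qquad Q\in\cQ_i^k .
\end{equation}

Let $k=1$. If $Q$ is at distance at least $2^i$ from the origin, then $\omega_j\lesssim2^{-M(i-j)}$ on $Q$. Otherwise $w(Q)\asymp2^{2i\beta_H}$, while the left-hand side is $O(2^{2j\beta_H})$.

Let $k\ge2$. It is enough to bound, uniformly in $Q_0\in\cQ_j$, the probability that $q_1+\dots+q_k\in Q_0$ under the law $w\1_Q/w(Q)$. This probability is a product over the coordinates $a$. Fix $a$, and set $R=2^{j\fs_a}$ and $N=2^{(i-j)\fs_a}$. The $a$-th coordinate of $q_t$ ranges over an interval made of $N$ dyadic intervals of length $R$. Let $p_t$ be the vector of their probabilities. Such a dyadic interval $I$ has weight comparable to $R\,(R+\operatorname{dist}(0,I))^{1-2H_a}$. Hence the $l$-th closest to the origin has probability at most a constant times
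\[
N^{-1}+N^{2H_a-2}\,l^{1-2H_a}.
\]
With $k'=k/(k-1)$, we deduce that
\[
\|p_t\|_{\ell^{k'}}\lesssim N^{-\min(1/k,\,2(1-H_a))}\log(2N).
\]
By Young's inequality, on $\Z$ or on a cyclic group, $\|p_1*\dots*p_k\|_{\ell^\infty}\le\prod_t\|p_t\|_{\ell^{k'}}$. The coordinate $a$ thus contributes at most a constant times $N^{-\min(1,\,2k(1-H_a))}\log^k(2N)$. Taking the product over $a$ gives \eqref{resonance}. \qed

\subsection{Proof of Proposition \ref{prop:alias}}

For $M$ large, $[\jb{2^{-j}\cdot}^{-M}w]_j\lesssim2^{2j\beta_H}$. It is therefore enough to bound the profiles by $2^{2j|\ell|_\fs}\jb{2^{-j}q}^{-M}w(q)$, with an extra factor $2^{j-n}$ for the difference. For $\eta'$, this follows directly from \eqref{typeH}; note that in case $(ii)$ its spectrum lies in $\mathcal D_n$. In case $(i)$, the bound for the difference follows from $|m-m'|(2^{-n}\zeta)\lesssim2^{-n}|\zeta|\jb{2^{-n}\zeta}^{-M}$.

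Consider the difference in case $(ii)$. Let $c(\zeta)=\int_{[0,1]^D}e_\zeta$. By Poisson's formula,
\[
\eta=\int c(2^{-n}\zeta)\sum_{\zeta'\in\zeta+2^n\Z^D}\widehat\varrho(2^{-n}\zeta')\,e_{\zeta'}\ W(d\zeta).
\]
Let $\bar\zeta$ be the representative of $\zeta$ in $\mathcal D_n$. If $j\le n-4$, the $j$-th block only retains $\zeta'=\bar\zeta$, with $|\bar\zeta|\le2^{j+2}$, and the filter defining $\eta'$ equals $1$ at this point. Moreover, $c(0)=\widehat\varrho(0)=1$. Hence $\partial^\ell(\eta-\eta')_{(j)}(z)=\int a\,dW$, with
\[
|a(\zeta)|\lesssim2^{j|\ell|_\fs}\,\1_{\{|\bar\zeta|\le2^{j+4}\}}\Big(2^{j-n}\1_{\{\zeta=\bar\zeta\}}+|c(2^{-n}\zeta)|\,\1_{\{\zeta\ne\bar\zeta\}}\Big).
\]
If $j>n-4$, the same bound follows from the decay of $\widehat\varrho$. The term $\zeta=\bar\zeta$ has the required size.

For the aliased term, we use that $c$ vanishes when a coordinate is a non-zero integer. Set $R_a=2^{n\fs_a}$, and let $q\in\Z^D\cap\mathcal D_n$ and $l\in\Z^D$. On the unit cube based at $q+2^nl$,
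\[
|c(2^{-n}\zeta)|^2=\prod_a\frac{\sin^2(\pi\zeta_a/R_a)}{(\pi\zeta_a/R_a)^2}\lesssim\prod_{a:\,l_a\ne0}\Big(\frac{1+|q_a|}{|l_a|R_a}\Big)^2 .
\]
By \eqref{typeH}, the integral of this function against $\mu$ over the cube is at most a constant times
\[
w(q)\prod_{a:\,l_a\ne0}\Big(\frac{1+|q_a|}{|l_a|R_a}\Big)^{1+2H_a}.
\]
Since $H_a>0$, the sum over $l\ne0$ converges. It is $O(2^{j-n}w(q))$ when $|q|\lesssim2^j$, as required. \qed

\subsection{Proof of Theorem \ref{thm:frac}}

\textit{Step 1: Convergence.} Fix $\gamma$, a small $\kappa$, and $\nu\in(0,\frac12]$ with $\kappa+\nu\le\beta-\beta_H$. Set $\delta=2^{-\nu n}$, so that $\delta^{-1}2^{(j-n)/2}\le2^{\nu j}$. By Proposition \ref{prop:alias}, the fields $\eta$, $\eta'$ and $\delta^{-1}(\eta-\eta')$ satisfy \eqref{N} with degree $-\beta+\kappa$. Since $\cF$ is finite, (H1) holds for some exponents $\theta_k<\theta_k(H)$. By Propositions \ref{prop:norm2} and \ref{prop:model}, the two models are at distance $O(2^{-\nu n})$ in every $L^p(\Omega)$.

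The filter $m$ at level $n+1$ is the filter $m(2^{-1}\cdot)$ at level $n$. So case $(i)$ of Proposition \ref{prop:alias} shows that all the filters give geometrically convergent sequences, with a common limit. Case $(ii)$ extends this to the grid approximations.

\medskip\noindent
\textit{Step 2: The three equations.} We use \eqref{count}, and the fact that $\theta_k(H)$ is non-decreasing for $k\ge2$. The only tree with $r(T)=1$ and $\df(T)=0$ is the noise itself. So a branched tree that contains a noise has degree at least $-\beta+\min(1,b-\beta)$. This exceeds $-\theta_1(H)$ when $\beta$ is close to $\beta_H$.

For \eqref{E1} and \eqref{E2}, a tree with $r(T)\ge2$ has degree at least $b-2\beta$. For $\beta$ close to $\beta_H$, this exceeds $-\theta_2(H)=2\Lambda_2(H)-2\beta_H$ as soon as $\Lambda_2(H)<b/2$.

For \eqref{E3}, a tree with $r(T)\ge3$ has degree at least $6-3\beta$, and the condition for odd $k\ge3$ follows from $\Lambda_3(H)<2$. If $\df(T)=0$, the tree is a full ternary tree, so that $r(T)$ is odd. A tree with $r(T)\ge2$ even therefore has degree at least $4-2\beta$, and we conclude with $\Lambda_2(H)\le\Lambda_3(H)<2$.

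\medskip\noindent
\textit{Step 3: Sharpness.} Let $k=r(\tau_*)$, and let $s=1,2,3$ be the number of kernel edges of $\tau_*$. The failure of the second inequality in \eqref{table} means that $k\Lambda_k(H)\ge2s$. Choose $\varphi$ with $|\widehat\varphi|\ge\frac12$ on $[-k,k]^D$.

The counterterms do not affect the $k$-th chaos. Both approximation procedures, when applied to $e_\zeta$ instead of $\xi$, converge uniformly to $e_\zeta$. Since $K$ is integrable, the chaos kernels converge pointwise, and Fatou's lemma gives
\[
\liminf_n\E|(\PPi^n\tau_*)(\varphi)|^2\gtrsim\int|\widehat\varphi(\zeta_1+\dots+\zeta_k)|^2\prod_{t=1}^s|\widehat K(\zeta_t)|^2\,\mu^{\otimes k}(d\zeta).
\]
The set $\mathcal A=\{a:\,H_a<1-\frac1{2k}\}$ is not empty. For $j$ large, consider the unit cubes based at points $q_1,\dots,q_k$ such that $q_1+\dots+q_k=0$ and, for $t<k$,
\[
q_{t,a}\in[2^{j\fs_a},2^{j\fs_a+1})\ \text{ if }a\in\mathcal A,\qquad q_{t,a}=0\ \text{ if }a\notin\mathcal A .
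\]
On these cubes $|\widehat K(\zeta_t)|\asymp2^{-2j}$. By \eqref{typeH}, they contribute at least a constant times
\[
2^{-4sj}\prod_{a\in\mathcal A}2^{j\fs_a(k-1+k(1-2H_a))}=2^{2j(k\Lambda_k(H)-2s)}\ge1 .
\]
These regions are disjoint as $j$ varies, and so the integral is infinite. The claim follows from \eqref{PZ}. \qed

\section{Back to the equations, and possible improvements}\label{sec:last}

\subsection{Proof of Corollary \ref{cor}}

We use two deterministic results. The first is \cite[Theorem 7.8 and Corollary 7.12]{Ha}. For every admissible spatially periodic model, the abstract version of \eqref{E1} has a unique maximal solution. Its existence time is positive and lower semicontinuous in the model, and before this time its reconstruction depends continuously on the model. This applies for all $\beta<2$: the solution is function-valued, all the trees have degree larger than $-2$ by \eqref{count}, and a H\"older initial datum gives $|\nabla u|^2$ an integrable singularity at $t=0$.

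The second is the renormalization theorem of \cite[Section 5]{BCCH}. For smooth $\eta$ and any constants $g$, the solution associated with $Z(\eta,g)$ is the classical solution of \eqref{ren-eq}, with $(\eta,g)$ in place of $(\xi^n,g_n)$.

Both approximations preserve spatial periodicity. The corollary therefore follows from Theorems \ref{thm:iff} and \ref{thm:frac}. \qed

\begin{remark}
For \eqref{E2} and \eqref{E3}, the solution is in general a distribution. The local theory of \cite[Section 5]{BCCH} then applies to the remainder obtained by subtracting a finite combination of the fields $\PPi\cI(\tau)$, with the initial datum prescribed for this remainder. Theorem \ref{thm:frac} provides the convergence of models that this theory takes as its input.
\end{remark}

\subsection{Open issues}

We end with three points that are not settled here.

\smallskip\noindent
\textit{Discretizing the heat operator.} With \eqref{grid}, equation \eqref{ren-eq} only involves finitely many increments of the noise on a bounded time interval, and no smoothing at a coarser scale is needed. Unlike \cite{DM}, however, we use a parabolic grid and a smooth interpolation, and we do not discretize $\partial_t-\Delta$. We have not tried to optimize the rate $\nu$.

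\smallskip\noindent
\textit{Special equations.} Our necessity statements concern the model, and for \eqref{E1} they use two independent noises. A particular equation may benefit from cancellations outside the range of \eqref{dalang}, as happens for a differential equation with a single driver.

\smallskip\noindent
\textit{The whole space.} Theorems \ref{thm:iff}--\ref{thm:frac} hold on $\R^{1+d}$, while Corollary \ref{cor} is stated on the torus. Solving the equations on $\R^d$ requires weighted estimates, which depend on the nonlinearity.

\begin{thebibliography}{99}

\bibitem{BH} I. Bailleul and M. Hoshino, \emph{Random models on regularity-integrability structures}, arXiv:2310.10202.

\bibitem{BM} P. Breuer and P. Major, \emph{Central limit theorems for non-linear functionals of Gaussian fields}, J. Multivariate Anal. 13 (1983).

\bibitem{BCCH} Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer, \emph{Renormalising SPDEs in regularity structures}, J. Eur. Math. Soc. 23 (2021).

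\bibitem{BHZ} Y. Bruned, M. Hairer and L. Zambotti, \emph{Algebraic renormalisation of regularity structures}, Invent. Math. 215 (2019).

\bibitem{CF} A. Chandra and L. Ferdinand, \emph{A flow approach to the generalized KPZ equation}, arXiv:2402.03101.

\bibitem{CH} A. Chandra and M. Hairer, \emph{An analytic BPHZ theorem for regularity structures}, arXiv:1612.08138.

\bibitem{CDOT} X. Chen, A. Deya, C. Ouyang and S. Tindel, \emph{A $K$-rough path above the space-time fractional Brownian motion}, arXiv:2009.03426.

\bibitem{ChHu} Z.-Q. Chen and Y. Hu, \emph{Solvability of parabolic Anderson equation with fractional Gaussian noise}, arXiv:2101.05997.

\bibitem{CQ} L. Coutin and Z. Qian, \emph{Stochastic analysis, rough path analysis and fractional Brownian motions}, Probab. Theory Related Fields 122 (2002).

\bibitem{Da} R. C. Dalang, \emph{Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s}, Electron. J. Probab. 4 (1999).

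\bibitem{De1} A. Deya, \emph{On a modelled rough heat equation}, Probab. Theory Related Fields 166 (2016).

\bibitem{De2} A. Deya, \emph{Construction and Skorohod representation of a fractional $K$-rough path}, Electron. J. Probab. 22 (2017).

\bibitem{DM} A. Deya and R. Marty, \emph{A full discretization of the rough fractional linear heat equation}, arXiv:2105.08977.

\bibitem{Du} P. Duch, \emph{Flow equation approach to singular stochastic PDEs}, Probab. Math. Phys. 6 (2025).

\bibitem{FV} P. Friz and N. Victoir, \emph{Differential equations driven by Gaussian signals}, Ann. Inst. Henri Poincar\'e Probab. Stat. 46 (2010).

\bibitem{GT} S. Gabriel and M. Tempelmayr, \emph{Weak universality for stochastic reaction-diffusion models with long-range correlated noise}, arXiv:2605.28677.

\bibitem{GH} M. Gerencs\'er and Y.-S. Hsu, \emph{Variance renormalisation in regularity structures -- the case of $2d$ gPAM}, arXiv:2602.17369.

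\bibitem{Ha} M. Hairer, \emph{A theory of regularity structures}, Invent. Math. 198 (2014).

\bibitem{HS} M. Hairer and R. Steele, \emph{The BPHZ theorem for regularity structures via the spectral gap inequality}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{Ho} M. Hoshino, \emph{KPZ equation with fractional derivatives of white noise}, Stoch. Partial Differ. Equ. Anal. Comput. 4 (2016).

\bibitem{Ku} A. Kupiainen, \emph{Renormalization group and stochastic PDEs}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis, \emph{A diagram-free approach to the stochastic estimates in regularity structures}, Invent. Math. 237 (2024).

\bibitem{LHW} S. Liu, Y. Hu and X. Wang, \emph{In search of necessary and sufficient conditions to solve parabolic Anderson model with rough noise}, arXiv:2206.02641.

\bibitem{OO} T. Oh and M. Okamoto, \emph{Comparing the stochastic nonlinear wave and heat equations: a case study}, Electron. J. Probab. 26 (2021).

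\bibitem{Sc} N. Schaeffer, \emph{Study of a fractional stochastic heat equation}, arXiv:2109.11780.

\end{thebibliography}

\end{document}
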